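\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\tor}{\mathrm{tor}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
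\newcommand{\F}{\mathbb F}
\newcommand{\M}{\mathbb M}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Fi}{F_\infty}
\newcommand{\Fs}{F^{\mathrm{sep}}}
\newcommand{\Fa}{F^{\mathrm{ab}}}
\newcommand{\Fx}{\F_q^\times}
\newcommand{\oF}{\overline{\F}}
\newcommand{\tY}{\widetilde Y}
\newcommand{\hA}{\widehat A}

\begin{document}

\title[Torsion of Drinfeld modular Jacobians]{The torsion subgroups of Drinfeld modular Jacobians over abelian extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\fn$ be an ideal of $\F_q[T]$ with $s\geq 1$ prime divisors, and let $J(\fn)$ be the Jacobian of the Drinfeld modular curve of full level $\fn$. We prove that the torsion of $J(\fn)$ over the maximal abelian extension of $\F_q(T)$, modulo the cuspidal divisor class group, is $(\Z/(q-1)\Z)^{2^{s-1}-s}$. At the characteristic, the torsion is cuspidal even over the separable closure. We also determine, modulo cuspidal classes, the torsion of $J_0(\fn)$ and $J_1(\fn)$ over $\F_q(T)$ and over $\oF_q(T)$. No level and no prime is excluded.
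\end{abstract}

\maketitle

\section{Introduction}

\subsection{Torsion of classical modular Jacobians}
Differences of cusps give torsion points on the Jacobian of a modular curve, and one can ask whether they account for all the torsion over a given field. For $J_0(N)$ over $\Q$ with $N$ prime, this was conjectured by Ogg and proved by Mazur \cite{Mazur}. Ohta \cite{Ohta} treated square-free $N$, apart from the prime $2$ and in some cases $3$. Recently Najman, Nie, Wei, Zhu and Zou \cite{NNWZZ} settled $J_0(N)$ and $J_1(N)$ over $\Q$ for all $N$, using the unbounded denominators theorem \cite{CDT}. Over cyclotomic fields, \cite[Thm.~1.7]{NNWZZ} and \cite{Lupoian} give positive results away from certain primes, and \cite{NNWZZ} gives non-cuspidal points of order $2$.

\subsection{Torsion of Drinfeld modular Jacobians}
Let $q$ be a power of a prime $p$, let $A=\F_q[T]$ and $F=\F_q(T)$, and let $\Fa\subset\Fs$ be the maximal abelian and separable extensions of $F$. Let $\fn$ be a non-zero proper ideal of $A$, and put $|\fn|=\#(A/\fn)$. The curves $Y_0(\fn)$, $Y_1(\fn)$, $Y(\fn)$ classify Drinfeld modules of rank $2$ with a cyclic submodule of order $\fn$, a point of order $\fn$, and a basis of the $\fn$-torsion, respectively. We write $X_0(\fn)$, $X_1(\fn)$, $X(\fn)$ for their compactifications and $J_0(\fn)$, $J_1(\fn)$, $J(\fn)$ for the Jacobians. The first two curves are geometrically connected over $F$. The field of constants of $X(\fn)$ is the real cyclotomic function field $L_\fn^+\subset\Fa$, and its cusps are rational over $L_\fn^+$.

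Let $\cC(\fn)\subset J(\fn)$ be the group generated by the differences of cusps. For $i=0,1$, let $\cC_i(\fn)\subset J_i(\fn)(F)$ be the group of classes of $F$-rational cuspidal divisors of degree $0$. These groups are finite \cite{GekelerIJM}. The analogue of Ogg's conjecture is the following; see \cite{AHP}.

\begin{conj}\label{conj}
$J_0(\fn)(F)_\tor=\cC_0(\fn)$.
\end{conj}

P\'al \cite{Pal} proved this for prime $\fn$. The equality of the $\ell$-primary parts for $\ell\nmid q(q-1)$ was proved by Papikian and Wei \cite{PW} for square-free $\fn$, and by Ho \cite{Ho} for prime powers.

The general form of the question replaces $X_0(\fn)$ by $X(\fn)$, which covers all modular curves of level $\fn$, and $F$ by $\Fa$, over which all cusps of all levels are rational. Our main result answers it at every prime.

\begin{thm}\label{thmA}
Let $s$ be the number of distinct prime divisors of $\fn$.
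\begin{enumerate}
\item Every torsion point of $J(\fn)(\Fa)$ is rational over $L_\fn^+$, and
$$J(\fn)(\Fa)_\tor/\cC(\fn)\cong\big(\Z/(q-1)\Z\big)^{2^{s-1}-s}.$$
\item Every point of $p$-power order in $J(\fn)(\Fs)$ or $J_1(\fn)(\Fs)$ is the class of a cuspidal divisor. If $\fn$ is square-free, then $J_0(\fn)(\Fs)$ has no $p$-torsion.
\end{enumerate}
\end{thm}

Thus the torsion of $J(\fn)(\Fa)$ is cuspidal exactly when $q=2$ or $s\leq 2$. For the curves defined over $F$ we obtain the following, which includes Conjecture \ref{conj}.

\begin{thm}\label{thmB}
Put $\epsilon=2$ if all prime divisors of $\fn$ have even degree, and $\epsilon=1$ otherwise. Then $J_1(\fn)(\oF_q(T))_\tor=\cC_1(\fn)$, $J_0(\fn)(F)_\tor=\cC_0(\fn)$, and
$$J_0(\fn)(\oF_q(T))_\tor/\cC_0(\fn)\cong\bigoplus_{v\mid\fn,\ v\text{ prime}}\Z\Big/\frac{|v|-1}{q^\epsilon-1}\Z.$$
\end{thm}

The proof runs as follows. We collect the functions of all levels with divisor divisible by $m$ into one representation $V$ of $\GL_2$ of the finite adeles. A class in $V$ has a harmonic cochain, which we view as a measure on $\Fi$. In Section \ref{s2} we show that these measures nearly determine the class. In Section \ref{s3} we show that they come from the universal distribution $E$ of rank $2$. For $m$ prime to $p$ this uses Fourier coefficients. For $m=p$ these are not available, and we differentiate with respect to $T$ instead (Proposition \ref{propA}); this is where separability enters. In Section \ref{s4} we read off the non-cuspidal points from $H^1(\Fx,E)$.

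\begin{rem}
The passage from torsion points to Eisenstein harmonic cochains is due to P\'al \cite{Pal}, and is the basis of \cite{PW}. Proposition \ref{propSplit} follows the strategy of \cite{CDT}, a dimension bound played against raising the level, and its role is that of unbounded denominators in \cite{NNWZZ}. Describing modular units by distributions goes back to Kubert and Lang \cite{KL}, and we compute $H^1(\Fx,E)$ by Anderson's method \cite{Anderson}. The series in Proposition \ref{propA} correspond to $A$-expansions in the sense of \cite{Petrov}. Lemma \ref{lemInt}(2) is a global relative of Hesselholt's conjecture, proved in equal characteristic in \cite{HP}.
\end{rem}

\section{Kummer classes and Hecke operators}\label{s2}

\subsection{Notation}
We identify an ideal of $A$ with its monic generator. The letters $v,w$ denote primes of $A$, with completions $F_v\supset\cO_v\supset\F_v$. For a finite non-empty set $S$ of primes, put $F_S=\prod_{v\in S}F_v$ and $\cO_S=\prod_{v\in S}\cO_v$, and let $A_S$ be the ring of $S$-integers. Let $F_+\subset F^\times$ be generated by all primes, and $F_{S,+}$ by those in $S$. Let $\A\supset\hA$ be the finite adeles. We write $\Fi=\F_q((1/T))$, $\C_\infty$ for its completed algebraic closure, $\Omega=\C_\infty-\Fi$, and $|z|_i$ for the distance from $z$ to $\Fi$. We fix $\Fs\subset\C_\infty$.

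Let $C$ be the Carlitz module and $\tilde\pi$ its period, so that $1<|\tilde\pi|\leq q^2$. Put
$$\lambda(z)=\exp_C(\tilde\pi z),\quad t_\fn=1/\lambda(z/\fn),\quad L_\fn=F(\lambda(1/\fn)),\quad \Fi'=\Fi(\tilde\pi).$$
An element $\sigma\in\hA^\times$ acts on the fields $L_\fn$ by $\lambda(u)\mapsto\lambda(\sigma u)$, and $L_\fn^+$ is the fixed field of $\Fx$. A finite abelian extension of $F$ in which $\infty$ splits completely lies in some $L_\fn^+$ \cite{Hayes}.

Put $G=\GL_2(\A)$, $G_v=\SL_2(F_v)$, $K_v=\SL_2(\cO_v)$, $K^S=\prod_{v\notin S}\GL_2(\cO_v)$, and
$$n(y)=\begin{pmatrix}1&y\\0&1\end{pmatrix},\qquad[\sigma]=\begin{pmatrix}1&0\\0&\sigma^{-1}\end{pmatrix},\qquad\Sigma=\{[\sigma]\mid\sigma\in\hA^\times\}.$$
We view $F^\times$ as scalar matrices. Let $N_v=n(F_v)$, let $I_v$ be the augmentation ideal of $\Z[N_v]$, and let $I_S=\prod_{v\in S}I_v$. Representations and cocycles are smooth. We use two standard facts.
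\begin{itemize}
\item[(F1)] A proper open subgroup of $G_v$ is compact. So a vector fixed by $N_v$, or by $K_v$ and $n(v^{-1})$, is fixed by $G_v$.
\item[(F2)] Away from $p$, the cohomology of $\SL_2(\F_v)$ has period dividing $4$, and $H_1$, $H_2$ vanish (cf.\ \cite[VI.9]{Brown}). So $H^1$ and $H^2$ of $K_v$, and of products of such groups and pro-$p$ groups, vanish for trivial prime-to-$p$ torsion coefficients.
\end{itemize}
Throughout, either $m=p$ or $m$ is prime to $p$, and $R=\Z/m\Z$.

\subsection{Kummer classes}
For the basic theory of the modular curves we refer to \cite{Drinfeld,GekelerLNM}. Let $M_\fn$ be the affine surface over $F$ classifying Drinfeld modules $T+\mathsf g\tau+\Delta\tau^2$ (not up to isomorphism) with a basis of the $\fn$-torsion. The group $\mathbb G_m$ acts on it by rescaling, and the homogeneous rational functions are the meromorphic modular forms. A non-zero torsion point is a unit of weight $-1$, so $M_\fn\cong Y(\fn)\times\mathbb G_m$. The geometric component $\tY(\fn)=M_\fn\otimes_{L_\fn^+}\Fs$ is an \'etale $\SL_2(A/\fn)$-covering of
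$$\tY(1)=\mathrm{Spec}\,\Fs[\mathsf g,h^{\pm1}],\qquad h^{q-1}=-\Delta.$$
The group $G$ acts on the tower $(M_\fn)$ through isogenies with derivative $1$. For a lattice $\Lambda$ of row vectors in $F^2$ and $0\neq u\in F^2/\Lambda$, the torsion point $e_\Lambda(u)$ is a unit on the tower, and $g\,e_\Lambda(u)=e_{\Lambda g^{-1}}(ug^{-1})$.

For a smooth variety $M$, let $V(M)$ be the group of rational functions with divisor divisible by $m$, modulo $m$-th powers and modulo the constants of each component. We write it additively. If $\cU(M)$ is the group of units modulo constants, then
\begin{equation}\label{eqKummer}
0\to\cU(M)/m\to V(M)\to\Pic(M)[m]\to0
\end{equation}
is exact. By Hilbert's Theorem 90, separable extension of scalars is injective on $V(M)$. If $Y$ is one of our affine curves, over a field $k$ over which some cusp is rational, then $\Pic(Y)_\tor$ is $J(k)_\tor$ modulo the classes of $k$-rational cuspidal divisors. So our task is to compute $\Pic(Y)_\tor$.

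\begin{lem}\label{lemDescent}
The group $V(M_\fn\otimes_F\Fs)$ is finite and embeds in $V(M_\fn\otimes_F\C_\infty)$. For $F\subset k\subset\Fs$, its group of $\Gal(\Fs/k)$-invariants is $V(M_\fn\otimes_Fk)$. If $p\nmid m$, it is unramified at all $v\nmid\fn$.
\end{lem}
\begin{proof}
Up to a power of a torsion point, a class is given on each component by a function on $X(\fn)$ with divisor $mD+D'$, where $D'$ is cuspidal with coefficients in $[0,m)$. Giving the class amounts to giving $D'$ and the divisor class of $D$. Now use that the cusps are rational, that divisor classes on a curve with a rational point satisfy descent, and that $J(\fn)$ has good reduction at $v\nmid\fn$.
\end{proof}

Put $V=\varinjlim V(M_\fn)$ and $V'=\varinjlim V(\tY(\fn))$. Then $V$ is a representation of $G/F^\times$, and $V\subset V'$ as representations of $\SL_2(\A)$. For $m=p$ the transition maps are injective, since the coverings are separable. For $p\nmid m$ we have $V(\tY(\fn))=H^1(\tY(\fn),\mu_m)$. By (F2) and Hochschild--Serre, this is the subgroup of $V'$ fixed by $\widehat\Gamma(\fn)=\ker(\SL_2(\hA)\to\SL_2(A/\fn))$. In the same way
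\begin{equation}\label{eqh}
(V')^{\SL_2(\hA)}=V(\tY(1))=Rh\qquad(p\nmid m).
\end{equation}
Note that $h$ has order $|\fn|$ in $t_\fn$, which is a power of $p$.

\subsection{Expansions and measures}
We evaluate forms on the lattice $\tilde\pi(Az+A)$. A form on $M_\fn$ then becomes a meromorphic function on $\Omega$ defined over $\Fi'$. It has an expansion in $L_\fn((t_\fn))$, on whose coefficients $[\sigma]$ acts as $\sigma$.

\begin{lem}\label{lemInt}
Let $k\supset L_\fn$ be a finite Galois extension of $F$, let $B$ be the integral closure of $A$ in $k$, and put $t=t_\fn$.
\begin{enumerate}
\item A form of level $\fn$ over $k$ whose divisor on $\tY(\fn)$ is $m$ times a $k$-rational divisor has expansion $ct^nf_1y^m$, with $c\in k^\times$, $f_1\in1+tB[[t]]$ and $y\in\mathrm{Frac}\,B[[t]]$.
\item $H^1(\Gal(k/F),1+tB[[t]])=0$.
\end{enumerate}
\end{lem}
\begin{proof}
The ring $B[[t]]$ is regular, with Picard group $\Pic(B)$. Hence $\mathcal R_B=F\otimes_AB((t))$ is factorial, with units $k^\times\times t^\Z\times(1+tB[[t]])$. The expansions of $\mathsf g$ and $\Delta^{\pm1}$ have coefficients in $A$, and torsion points are integral over $A[\mathsf g,\Delta^{\pm1}]$. So regular functions have expansions in $\mathcal R_B$, and (1) follows by pulling back the divisor. For (2), $\mathcal R_B$ is a Galois extension of $\mathcal R_A$, so $H^1(\Gal(k/F),\mathcal R_B^\times)\subset\Pic(\mathcal R_A)=0$.
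\end{proof}

A \emph{measure} is a finitely additive function on compact open sets. Over any complete field between $\Fi$ and $\C_\infty$, every divisor on $\Omega$ is principal, and van der Put's map identifies the units on $\Omega$ modulo constants with the $\Z$-valued measures on $\Fi$. Here $z-u$ corresponds to the Dirac measure $\delta_u$. Both facts are proved by convergent products of rational functions; see \cite[\S2.7]{FvdP}.

A form $f$ representing $\xi\in V'$ is therefore a unit times an $m$-th power on $\Omega$. Let $\mu_\xi$ be the measure of this unit modulo $m$. For a class on $M_\fn\otimes_F\Fs$, we take the measure of its restriction to $\tY(\fn)$. Thus $\mu_\xi$ lies in the group $\cM$ of $R$-valued measures on $\Fi$ which are periodic under some non-zero ideal of $A$. The group $n(\A)$ acts on $\cM$ by translations, and $\xi\mapsto\mu_\xi$ commutes with it.

Extend $\mu_\xi$ to $\mathbb P^1(\Fi)$ so that its total mass is minus the weight of $f$. The extension is $\GL_2(F)$-equivariant in $\xi$. If $\mu_\xi=0$, the extension is a multiple of $\delta_\infty$ invariant under a congruence subgroup, so it vanishes, and $f$ can be taken of weight $0$. Since $\GL_2(F)\Sigma$ is dense in $G$, for $\xi\in V$ we get
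\begin{equation}\label{eqDense}
\mu_{g\xi}=0\text{ for all }g\in\Sigma\quad\Longrightarrow\quad\mu_{g\xi}=0\text{ for all }g\in G.
\end{equation}

\begin{prop}\label{propSplit}
Let $\xi\in V(M_\fn\otimes_F\Fs)$. If all translates of $\xi$ under $G\times\Gal(\Fs/F)$ have measure $0$, then $\xi=0$.
\end{prop}
\begin{proof}
As $G$ permutes the components transitively, it suffices to treat the restriction to $\tY(\fn)$. If $m=p$, it is represented by a function of weight $0$ which is a $p$-th power on $\Omega$. Its differential vanishes, and Lemma \ref{lemDescent} applies.

Otherwise we may assume that $m=\ell$ is prime. Let $\cN_\fn\subset V(\tY(\fn))$ consist of the restrictions of all classes as in the statement. We first show that
\begin{equation}\label{eqBound}
\dim\cN_\fn=O(\deg\fn).
\end{equation}

Represent a basis by regular functions $f_1,\dots,f_r$ on $Y(\fn)$ over a field $k$ as in Lemma \ref{lemInt}. For each $\iota\in\Gal(k/F)$, the series $\iota f_i$ is the expansion of a translate of $f_i$. It is therefore the $\ell$-th power of a holomorphic function on $\Omega$. This root is invariant under the unipotent elements of $\Gamma(\fn)$, as they have order $p$. In particular, the order of $f_i$ in $t$ is divisible by $\ell$. By Lemma \ref{lemInt}, after scaling, $f_i=y_i^\ell$ with $y_i\in B((t))$.

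By Kummer theory the $\ell^r$ monomials $y^\alpha$ with $0\leq\alpha_i<\ell$ are linearly independent over $k(j)$, where $j=\mathsf g^{q+1}/\Delta$. Let $P_D$ be the space of sums
$$f=\sum_\alpha\sum_{n=0}^Db_{\alpha,n}j^ny^\alpha,\qquad b_{\alpha,n}\in B,\quad|\iota b_{\alpha,n}|\leq q^D\text{ for all }\iota.$$
By Riemann--Roch, $\dim_{\F_q}P_D\sim\ell^r[k:F]D^2$ as $D\to\infty$.

Let $0\neq f\in P_D$ have leading term $\beta t^\nu$, so $\beta\in B$. Put $\Phi(z)=(\iota f)(\fn z)$ and $a=T^3\fn^4$. The function $\Phi$ is a Laurent series in $t_1$ and is invariant under $z\mapsto z/(\fn^2z+1)$. Reduction to the fundamental domain gives $\log_q|j(z)|\leq c_1\max(|z|_i,|z|_i^{-1})$; the constants $c_1,c_2,c_3$ depend only on $q$. So for large $D$,
$$|\Phi(z)|\leq q^\Theta\quad\text{when }|a|^{-1}\leq|z|_i\leq1,\qquad\Theta=c_2|a|D.$$
The function $\tilde\pi t_1$ maps $\{|z|_i\geq1\}/A$ onto the punctured closed unit disc, and $|\tilde\pi t_1|\leq|z|_i^{-1}$ there. If $\nu\leq0$, Cauchy's inequality gives $|\iota\beta|\leq q^\Theta$.

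If $\nu>0$, the maximum principle gives $|\Phi(z)|\leq q^\Theta|z|_i^{-\nu}$ for $|z|_i\geq1$. The product
$$\prod_{\deg b<\deg a}\Phi\Big(\frac{z+b}a\Big)$$
is $A$-periodic with leading term $(\iota\beta)^{|a|}t_1^\nu$. For $|z|=|z|_i=1$, each factor has absolute value at most $q^\Theta$. The factor with $b=-a/\fn^2$ equals $\Phi(\fn^{-2}-T^3/z)$, so it has absolute value at most $q^{\Theta-3\nu}$. As $|\tilde\pi|\leq q^2$, Cauchy's inequality gives $|\iota\beta|\leq q^{\Theta-\nu/|a|}$. By the product formula, $\nu\leq|a|\Theta$.

For large $D$ we also have $\nu\geq-q|\fn|D$. For each $\nu$, the possible $\beta$ lie in a space of dimension $[k:F]\Theta+O(1)$. Filtering $P_D$ by $\nu$ and letting $D\to\infty$, we get $\ell^r\leq c_3|a|^3$. This proves \eqref{eqBound}.

Suppose now that $\xi\in\cN_\fn$ is moved by $n(y)$ for some $y\in F_v$. Its translate by $\diag(v^i,v^{-i})\in G_v$ lies in $\cN_{\fn v^{2i}}$ and is moved by $n(v^{2i}y)$. So $\cN_{\fn v^{2i}}\otimes\oF_\ell$ contains a character of $n(\cO_v)$ with conductor exponent at least $2i-O(1)$. This character has at least $|v|^{i-O(1)}$ conjugates under the diagonal matrices of $K_v$, contradicting \eqref{eqBound}. By (F1) and \eqref{eqh}, $\cN_\fn\subset Rh$. Comparing orders in $t$ gives $\cN_\fn=0$.
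\end{proof}

\subsection{Hecke operators}
On $\GL_2(\cO_v)$-fixed vectors, let $Z_v$ be the action of the scalar $v\in F_v^\times$, and let
$$T_v=\sum_{y\in\F_v}\begin{pmatrix}v&y\\0&1\end{pmatrix}+\begin{pmatrix}1&0\\0&v\end{pmatrix},$$
with matrices in $\GL_2(F_v)$. We call a vector \emph{Eisenstein outside $S$} if it is fixed by $K^S$ and killed by $T_v-Z_v-|v|$ for all $v\notin S$. Put $L=\Fs$ if $m=p$, and $L=\Fa$ otherwise.

\begin{prop}\label{propES}
\begin{enumerate}
\item Every $\xi\in V$ is Eisenstein outside some $S$.
\item $\Gal(L/F)$ acts on $V(M_\fn\otimes_FL)$ through an abelian extension in which $\infty$ splits completely. Hence $V(M_\fn\otimes_{L_\fn^+}L)\subset V$.
\end{enumerate}
\end{prop}
\begin{proof}
We claim that on $V(M_\fn\otimes_F\Fs)$, for almost all $v$ and every Frobenius element $\varphi$ above $v$,
\begin{equation}\label{eqES}
T_v=|v|\varphi^{-1}+\varphi Z_v.
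\end{equation}
On the restriction of a torsion point $e$ to a component, we may check this after multiplying by a power of $e$ of weight $0$, as follows. The product of the images of $e$ under the $|v|+1$ isogenies of degree $|v|$ is $e^{|v|}\,Z_ve$. Moreover $T_v$, $\varphi^{-1}$ and $\varphi Z_v$ permute the components in the same way, through the determinant. This gives \eqref{eqES} on such classes.

For a function $f$ of weight $0$, the Eichler--Shimura congruence relation says that $T_vf$ and $(\varphi^{-1}f)^{|v|}\,\varphi Z_vf$ have the same reduction. By Lemma \ref{lemDescent} there are finitely many classes, and the non-trivial ones are geometrically non-trivial. So they stay non-trivial modulo almost all places, and \eqref{eqES} follows. This proves (1).

For $m=p$, \eqref{eqES} and Chebotarev's theorem show that the Galois action is given by Hecke operators, so it is abelian. For $p\nmid m$ it is abelian by the choice of $L$. An element $\gamma$ of the decomposition group at $\infty$ preserves measures, since the uniformization is defined over $\Fi$. It also commutes with the actions of $G$ and of the Galois group. So $(\gamma-1)\xi=0$ by Proposition \ref{propSplit}. The last assertion follows from Lemma \ref{lemDescent}, because the extension in (2) lies in some $L_\fm^+$.
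\end{proof}

Let $\overline\cM$ be $\cM$ modulo the translation-invariant measures. For $m=p$ there are none. For $p\nmid m$ they are the multiples of Haar measure, and the measures of mean $0$ form a complement. Since $A[1/v]$ is dense in $\Fi$, we have $\overline\cM{}^{N_v}=0$.

Let $\cK$ be the space of smooth functions $G\to\overline\cM$ which are left equivariant under $n(\A)$ and $\diag(F_+,F^\times)$, with $G$ acting by right translation. Define
$$\rho:V\to\cK,\qquad\rho(\xi)(g)=\mu_{g\xi}.$$

\begin{lem}\label{lemK}
\begin{enumerate}
\item $\cK^{N_v}=0$ for all $v$.
\item If $\rho(\xi)$ vanishes on $\Sigma$, then $\rho(\xi)=0$.
\item $\ker\rho\subset Rh$, and $\ker\rho=0$ if $m=p$.
\end{enumerate}
\end{lem}
\begin{proof}
An $N_v$-fixed function is fixed by the normal subgroup $G_v$, so its values lie in $\overline\cM{}^{N_v}=0$. In (2), \eqref{eqDense} gives $I_v\rho(\xi)=0$, and (1) applies. For $m=p$, (3) is Proposition \ref{propSplit}. Let $p\nmid m$ and $\rho(\xi)=0$. The extension of each $\mu_{g\xi}$ to $\mathbb P^1(\Fi)$ is invariant under all conjugates of $n(F)$, hence under $\SL_2(F)$. By strong approximation, $\mu_{g\gamma\xi}=\mu_{g\xi}$ for $\gamma\in\SL_2(\A)$. So $\gamma\xi=\xi$ by Proposition \ref{propSplit}, and \eqref{eqh} applies.
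\end{proof}

\section{Eisenstein measures}\label{s3}

\subsection{The universal distribution}
Let $\cS=\bigotimes'\cS_v=C_c^\infty(\A^2,\Z)$, with $(g\phi)(u)=\phi(ug)$. For a closed subgroup $H=\prod H_v$ of $\GL_2(\hA)$, let $E(H)$ be the $F_+$-coinvariants of $\cS^H$. Put $E=E(1)$ and $E_R=E\otimes R$. Let $\Xi_v$ be the set of primitive vectors in $\cO_v^2$. For a finite set $J$ of primes, put
$$Q_J(H)=\bigotimes_{v\in J}Q_v(H),\qquad Q_v(H)=C^\infty(\Xi_v/H_v,\Z)/\Z.$$

The characteristic functions of the lattices $v^i\cO_v^2$ span a copy of $\bigoplus_{i\in\Z}\Z$ in $\cS_v^{H_v}$, with quotient $\bigoplus_{i\in\Z}Q_v(H)$. In both, a scalar shifts $i$ according to its valuation. Taking tensor products, $\cS^H$ has an exhaustive filtration whose graded pieces are free over $\Z[F_+]$. So $\cS^H$ is free over $\Z[F_+]$, and $E(H)$ has an exhaustive filtration with graded pieces $Q_J(H)$.

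We call $H$ \emph{good} if each $H_v$ is topologically generated by elements which fix a vector of $\Xi_v$. The group $\widehat\Gamma(\fn)$ is good, since $\mathfrak{sl}_2(\F_v)$ is spanned by nilpotent matrices.

\begin{lem}\label{lemE}
Let $\M$ be an abelian group.
\begin{enumerate}
\item If $H$ is good, then $(E\otimes\M)^H=E(H)\otimes\M$.
\item Let $\M$ be prime-to-$p$ torsion, and let $H_v$ be trivial or a proper principal congruence subgroup of $K_v$. Then $H^1(K_v,Q_J(H)\otimes\M)=0$, and $H^0$ vanishes too if $v\in J$. In particular $H^1(K_v,E\otimes\M)=0$.
\item $E_R^{N_v}=0$. If $m=p$, then $H^1(G_v,E_R)=0$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) If a function $f$ on $\Xi_v$ is $H_v$-invariant modulo constants, then $g\mapsto gf-f$ is a homomorphism which kills the elements with a fixed point. So $f$ is invariant. This proves the claim on graded pieces, which suffices.

(2) The module $C^\infty(\Xi_v/H_v)$ is induced from a pro-$p$ subgroup of $K_v$. Apply (F2).

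(3) Let $F_+^v$ be generated by the primes other than $v$. As above, $\bigotimes'_{w\neq v}\cS_w$ is free over $\Z[F_+^v]$. A basis identifies $(\cS\otimes R)_{F_+^v}$ with $\cS_v\otimes\M$, where $\M$ is a free $R$-module. The element $v\in F_+$ acts by an operator $\varpi$. It is the scaling by $v$ times an invertible matrix whose entries are finite combinations of scalings by $\cO_v^\times$.

Let $\cF$ be the space of functions $F_v^2-\{0\}\to\M$ fixed by an open subgroup of $G_v$. Let $\cF_0$ consist of those with bounded support, and $\cF_\infty$ of those constant near $0$. The operator $\varpi$ acts on the exact sequence
$$0\to\cS_v\otimes\M\to\cF_0\oplus\cF_\infty/\M\to\cF/\M\to0.$$
Geometric series show that $\varpi-1$ is bijective on the middle term. Hence $E_R\cong(\cF/\M)^\varpi$. As $G_v$ is perfect and transitive on $F_v^2-\{0\}$, it fixes no non-zero vector of $\cF/\M$.

Let $m=p$, and let $c$ be a cocycle with values in $(\cF/\M)^\varpi$. By Moore \cite[\S10]{Moore}, the topological fundamental group of $G_v$ is the group of roots of unity of $F_v$. So topological central extensions of $G_v$ by $\M$ split, and $c$ lifts to a cocycle $\tilde c$ in $\cF$. The lift is unique, hence fixed by $\varpi$. Conjugation by $\diag(b^{-1},b)$ gives
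$$\tilde c(n(y))(0,b)=\tilde c(n(y/b^2))(0,1).$$
This vanishes for large $b$, hence for all $b$ by $\varpi$-invariance. So $f((0,1)g)=\tilde c(g)(0,1)$ defines $f\in\cF$ with $\tilde c(g)=gf-f$. Finally $\varpi f-f$ is $G_v$-invariant, so it is constant, and $c$ is a coboundary.
\end{proof}

If $\phi\in\cS$ has integral $0$, put
$$e_\phi=\lim_{X\to\infty}\prod_{\substack{(a,b)\in F^2-\{0\}\\|a|,|b|\leq X}}\big(\tilde\pi(az+b)\big)^{\phi(a,b)}.$$
Such $\phi$ are combinations of the functions $1_{u+\Lambda}-1_\Lambda$, for which $e_\phi=e_\Lambda(u)$. So $\phi\mapsto e_\phi$ is a $G$-equivariant homomorphism to the units of the tower.

For any $\phi\in\cS\otimes R$, put
$$\mu_\phi=\sum_{a\in F_+}\sum_{u\in F}\phi(a,-au)\,\delta_u\in\overline\cM.$$
If $p\nmid m$, we replace each inner sum by its representative of mean $0$. The inner sum is periodic under $a^{-1}$ times a fixed ideal, so in both cases almost all inner sums vanish on a given disc. We obtain a $G$-map
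$$\kappa:E_R\to\cK,\qquad\kappa(\phi)(g)=\mu_{g\phi}.$$
With $\Nm=\sum_{c\in\Fx}c$, the product formula for $e_\Lambda(u)$ gives
\begin{equation}\label{eqUnit}
\rho(e_\phi)=\kappa(\Nm\phi).
\end{equation}

\begin{prop}\label{propG}
\begin{enumerate}
\item The map $\kappa$ is injective.
\item Let $\xi\in V$ be Eisenstein outside $S$. If $m=p$, assume that $\rho(\xi)$ is fixed by $\Sigma$ modulo $\kappa(E_R)$. Then $I_S\rho(\xi)\subset\kappa(E_R)$.
\end{enumerate}
\end{prop}

The proof occupies the next two subsections. We extend functions on $F_S^2$ to $\A^2$ by the characteristic function of $\prod_{v\notin S}\cO_v^2$; they are then Eisenstein outside $S$. Put
$$\cB_S=I_S\,C_c^\infty(\cO_S^\times\times F_S,R).$$
A non-zero $x\in\ker\kappa$ comes from a function on some $F_S^2$, and $I_Sx\neq0$ by Lemma \ref{lemE}(3). The elements of $I_Sx$ come from functions supported on $F_S^\times\times F_S$. Cutting these by the valuations of the first coordinate and translating by $F_{S,+}$, we see that they come from $\cB_S$. So for (1) it suffices to show that $\kappa$ is injective on $\cB_S$.

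\subsection{Fourier coefficients}
\begin{proof}[Proof of Proposition \ref{propG} for $p\nmid m$]
We extend scalars to the free $R$-module $R\otimes\Z[\zeta_p]$, over which Fourier analysis on groups of exponent $p$ is valid. Let $\psi$ be a character of $\Fi/A$ which is trivial on no larger fractional ideal. It defines a character of $F/A=\A/\hA$. For $\Phi\in\cK$, let $W_\Phi(g)$ be the mean value of $\psi$ against the periodic measure $\Phi(g)$. Then
\begin{equation}\label{eqW}
W_\Phi(n(y)g)=\psi(y)W_\Phi(g).
\end{equation}

Let $\phi\in\cB_S$. In $\mu_\phi$ only monic polynomials $a$ prime to $S$ occur. The $a$-th term is invariant under $n(a^{-1}\cO_v)$ for $v\notin S$, so only $a=1$ contributes to $W$. Hence
$$W_{\kappa(\phi)}(\diag(\gamma_1,\gamma_2))=\int_{F_S}\phi(\gamma_1,-\gamma_2u)\psi(u)\,du\qquad(\gamma_1\in\cO_S^\times,\ \gamma_2\in F_S^\times).$$
By Fourier inversion this is a bijection from $\cB_S$ onto $C_c^\infty(\cO_S^\times\times F_S^\times)$. This proves (1).

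Let $\eta\in I_S\xi$. By \eqref{eqW}, $W_{\rho(\eta)}$ has compact support on $\cO_S^\times\times F_S^\times$. So it agrees there with $W_{\kappa(\phi)}$ for a unique $\phi\in\cB_S$. By uniqueness $\phi$ is fixed by $\Fx$. As $\Fx$ acts freely on $\cO_S^\times$, we have $\phi\in\Nm\cB_S$. By \eqref{eqUnit}, $\Phi=\rho(\eta)-\kappa(\phi)$ lies in $\rho(V)$. It is Eisenstein outside $S$.

Let $\gamma=\diag(\gamma_1,\gamma_2)\in G$. If $\gamma_1/\gamma_2$ is a unit outside $S$, then $W_\Phi(\gamma)=0$, by invariance under $F_+K^S$. If it is not integral outside $S$, then $W_\Phi(\gamma)=0$ by \eqref{eqW}. If it is integral at $v\notin S$, then
$$|v|W_\Phi(\gamma\,\diag(v,1))+W_\Phi(\gamma\,\diag(1,v))=W_\Phi(\gamma Z_v)+|v|W_\Phi(\gamma),$$
with matrices at $v$. By induction $W_\Phi(\gamma)=0$ for all diagonal $\gamma$. By equivariance under $\diag(1,F^\times)$, all non-constant Fourier coefficients of $\Phi(\gamma)$ vanish. So $\Phi=0$ by Lemma \ref{lemK}(2).
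\end{proof}

\subsection{Expansions in characteristic $p$}
In this subsection $m=p$. Let $\partial=d/dT$ on $\Fi'$, and let $d$ be the differential on $\Fi'((t))$ with respect to both $t$ and $T$. For an $\F_q$-valued measure $\mu$ on $\Fi/\fm$, put
$$\omega(\mu)=\int d\log\big(t^{-1}-\lambda(u/\fm)\big)\,d\mu(u),\qquad t=t_\fm.$$
Up to sign, its coefficients are $\int\lambda^n\,d\mu$ and $\int\lambda^n\partial\lambda\,d\mu$ for $n\geq0$. Polynomials in $\lambda$ are dense in the continuous functions, so $\omega(\mu)$ determines $\mu$. We call $\mu$ \emph{integral} if $\omega(\mu)=d\log f$ for some $f\in t^\Z(1+tB[[t]])$, where $B$ is the ring of integers of $L_\fm$.

\begin{lem}\label{lemIntegral}
For $\xi\in V(M_\fm)$, the measure $\mu_\xi$ is integral, and $\sigma\omega(\mu_\xi)=\omega(\mu_{[\sigma]\xi})$.
\end{lem}
\begin{proof}
Let $f$ represent $\xi$, and let $c$ be its leading coefficient. Lift $\mu_\xi$ to a $\Z$-valued measure on $\Fi/\fm$. The corresponding unit on $\Omega$ is the multiplicative integral of $t^{-1}-\lambda(u/\fm)$. Since $f$ and $\frac1p\mathrm{div}f$ are defined over $\Fi'$, the function $f$ is this unit times a constant times the $p$-th power of a periodic function defined over $\Fi'$. Hence $\omega(\mu_\xi)=d\log(f/c)$. Apply Lemma \ref{lemInt}(1).
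\end{proof}

We write $\delta_X$ for the counting measure of a discrete set $X\subset\Fi$.

\begin{prop}\label{propA}
Let $\mu$ be an integral $\F_p$-valued measure on $\Fi/\fm$ such that $\omega(\mu)$ is Galois invariant. Then $\mu=\sum_bc_b\,\delta_{\fm b^{-1}A}$, where $b$ runs over the monic polynomials and $c_b\in\F_p$.
\end{prop}
\begin{proof}
Write $\omega(\mu)=d\log f$. Each $\sigma f/f$ is killed by $d$, so it is a $p$-th power in $1+tB[[t]]$. The $p$-th roots form a cocycle, so by Lemma \ref{lemInt}(2) we may take $f\in t^\Z(1+tA[[t]])$. After rescaling, $\mu$ is a measure on $\Fi/A$ with
\begin{equation}\label{eqMom}
\int\lambda^n\,d\mu\in A,\qquad\int\lambda^n\partial\lambda\,d\mu\in A\qquad(n\geq0).
\end{equation}
The measures $\delta_{b^{-1}A}$ satisfy \eqref{eqMom}, since their differentials are $d\log C_b(1/t)$. We prove the expansion for all $\F_q$-valued $\mu$ satisfying \eqref{eqMom}; a linear projection $\F_q\to\F_p$ then gives the claim.

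For $a\in A$, let $l_a(u)$ be the coefficient of $T^{-1}$ in $au$. The products of the $l_a$ span the locally constant functions on $\Fi/A$. Let $\mu\neq0$, and let $r$ be minimal such that the functional
$$\Psi:\F_q[X_1,\dots,X_r]\to\F_q,\qquad\prod a_i(X_i)\mapsto\int\prod l_{a_i}\,d\mu$$
is non-zero. It suffices to show that $r=(q-1)n$, and that $r$ can be increased by subtracting a combination of the $\delta_{b^{-1}A}$ with $\deg b=n$. For $r=0$ this is clear, so let $r\geq1$.

The formula of Anderson and Thakur \cite{AT} is
$$\theta(X):=\sum_{j\geq0}\lambda(T^{-j-1})X^j=(-T)^{1/(q-1)}\prod_{j\geq0}\big(1-X/T^{q^j}\big)^{-1}.$$
It implies $\partial\theta=-\theta/(T-X)$. We have $C_a(\lambda(u))=\lambda(au)=\sum_j\lambda(T^{-j-1})\,l_{aT^j}(u)$. So \eqref{eqMom} gives, for every polynomial $y$ in the $X_i$,
$$\Psi\Big(y\prod_i\theta(X_i)\Big)\in A,\qquad\Psi\Big(\frac y{T-X_1}\prod_i\theta(X_i)\Big)\in A.$$
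The first relation forces $(-T)^{r/(q-1)}\in\Fi$, so $r=(q-1)n$.

Let $\mathcal Q$ be the ring of symmetric polynomials in the $X_i$ modulo the annihilator of $\Psi$. The first relation says that
$$P(T)=T^n\prod_{i,j}\big(1-X_i/T^{q^j}\big)^{-1}$$
is a monic polynomial of degree $n$ over $\mathcal Q$. By its definition,
\begin{equation}\label{eqP}
P(T^q)=P(T)\prod_i(T-X_i).
\end{equation}
The coefficient of $T^{-1}$ in the second relation shows that $P(X_1)$, and hence each $P(X_i)$, annihilates $\Psi$.

Extend $\Psi$ to the $\mathcal Q$-linear map
$$\widetilde\Psi:\mathcal Q[X_1,\dots,X_r]\to\mathrm{Hom}(\mathcal Q,\F_q),\qquad\widetilde\Psi(y)(c)=\Psi(cy).$$
The ring $\mathcal Q$ acts faithfully on the image. The map factors through $\mathrm{Sym}^r_{\mathcal Q}$ of the free module $\mathcal Q[X]/(P)$ of rank $n$.

It also kills the multiples of $q$-th powers in the symmetric algebra. Indeed, over $\oF_q$ the symmetric polynomials are spanned by the products $c(X_1)\cdots c(X_r)$. For $a\in A$, the function $l_{ca}^q$ is again a linear combination of the $l$'s. So the integrals in question involve only $r-q+1$ linear factors, and vanish by minimality.

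Modulo $q$-th powers, the part of degree $(q-1)n$ of the symmetric algebra on $n$ generators is free of rank one. An endomorphism acts on it by $\det^{q-1}$. Applying this over $\mathcal Q[T]$ to multiplication by $T-X$, we get $\prod_i(T-X_i)=P(T)^{q-1}$ in $\mathcal Q[T]$. So the coefficients of $P$ generate $\mathcal Q$. By \eqref{eqP} we have $P(T^q)=P(T)^q$, so they satisfy $c^q=c$. Hence $\mathcal Q$ is a finite product of copies of $\F_q$.

On each factor $P$ becomes a monic $b\in A$ of degree $n$. The corresponding component of $\Psi$ is a functional on the above line for $A/b$. The measure $\delta_{b^{-1}A}$ is summation over an $n$-dimensional $\F_q$-space. So it kills products of fewer than $r$ linear forms, and induces a non-zero functional on the same line. This completes the proof.
\end{proof}

We need more general series. Fix $S$, and let $\fm$ have exactly the primes of $S$ as its prime divisors. A \emph{cell} is an orbit in $F_S$ of the maps $u\mapsto\alpha u+\beta$ with $\alpha\in1+\fm\cO_S$ and $\beta\in\fm\cO_S$. A \emph{family of level $\fm$} is a collection $\nu=(\nu_a)$ of functions $F_S\to\F_p$, constant on cells and indexed by the monic $a\in A$ prime to $S$. Put
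$$\langle\nu\rangle=\sum_a\sum_{u\in a^{-1}A_S}\nu_a(u)\,\delta_u,$$
summed cell by cell. A cell meets $a^{-1}A_S$ in a coset $u_0+\fm b^{-1}A$, and each monic $b$ arises from finitely many pairs of an index and a cell. On a given disc almost all these cosets have cardinality divisible by $p$, so the sum converges. It does not depend on the level, and it is the limit of its truncations to compact subgroups of $F_S$.

The following properties will be used.
\begin{itemize}
\item[(a)] The map $\nu\mapsto\langle\nu\rangle$ commutes with translation by $F_S$. So $\langle\nu\rangle=0$ if $\nu$ is independent of one coordinate $u_v$.
\item[(b)] The measure $\langle\nu\rangle$ is integral, and $\sigma\omega(\langle\nu\rangle)=\omega(\langle\sigma\nu\rangle)$, where $\sigma\nu=\nu\circ\sigma^{-1}$. Indeed, the coset above contributes $d\log\big(C_b(1/t)-\lambda(bu_0/\fm)\big)$. This polynomial has coefficients in $B$, and $t^{|b|}$ times it tends to $1$. With Lemma \ref{lemIntegral}, $\mu_\xi=\langle\nu\rangle$ implies $\mu_{[\sigma]\xi}=\langle\sigma\nu\rangle$.
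\end{itemize}

\begin{proof}[Proof of Proposition \ref{propG} for $m=p$]
(1) For $\phi$ supported on $\cO_S^\times\times F_S$ we have $\mu_\phi=\langle\nu\rangle$, with $\nu_a(u)=\phi(a,-au)$. Choose the level so that all $\nu_a$ are supported in $\fm^{-1}\cO_S$. Push $\mu_\phi$ forward under multiplication on $\Fi/\fm$ by a polynomial $b\equiv1\pmod{\fm^2}$. The $a$-th term is preserved if $(a,b)=1$, and is killed otherwise. Letting $b$ be divisible by more and more primes, we see that $\mu_\phi=0$ implies $\nu_1=0$. Applied to the translates of $\phi$ by scalars in $\cO_S^\times$, this proves (1).

(2) We identify $V$ and $E_R$ with their images in $\cK$. By Lemma \ref{lemE}(1), the cocycle $x_\sigma=[\sigma]\xi-\xi$ takes values in
$$E_R^{K^S}=C_c^\infty(F_S^2,\F_p)_{F_{S,+}}.$$
For $\phi(a,b)$ on $F_S^2$, let $\phi^\flat=\prod_{v\in S}(1-\mathrm{ev}_v)\phi$, where $\mathrm{ev}_v$ substitutes $b_v=0$. Put
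$$\nu(\phi)_a(u)=\sum_{c\in F_{S,+}}\phi^\flat(ca,-cau).$$
For each $u$ the sum is finite. The $c$ that occur are bounded in $F_S$. So for a suitable $\fm$ all summands have level $\fm$, and vanish as soon as some $u_v\in\fm\cO_v$. By (a), $\langle\nu(\phi)\rangle=\mu_\phi$. The map $\phi\mapsto\nu(\phi)$ is $F_{S,+}$-invariant and $\Sigma$-equivariant.

For large $\fm$, then, $\nu(x_\sigma)$ is a cocycle of $(A/\fm)^\times$ with values in families of functions on
$$\{u\in F_S\mid u_v\notin\fm\cO_v\text{ for all }v\}\big/(1+\fm\cO_S).$$
The group acts freely on this set. So $\nu(x_\sigma)=\sigma\nu-\nu$ for such a family $\nu$, which has level $\fm^2$ when extended by zero. By Lemma \ref{lemIntegral}, (b) and Proposition \ref{propA},
$$\mu_\xi=\langle\nu\rangle+\sum_bc_b\,\delta_{\fm^2b^{-1}A}.$$

Let $\eta=\prod_{v\in S}(n(y_v)-1)\xi$ with $y_v\in F_v$. This operator kills the $b$-th term unless the $S$-part of $b$ lies in a finite set. It also makes the $\nu_a$ supported in one compact set. So $\mu_\eta$ is given by a family with compact support. The same argument applies to $z\xi$ for a scalar $z\in\cO_S^\times$. It gives $\mu_{z\eta}=\langle\nu^z\rangle$, where we choose $\nu^z$ to depend only on $z\eta$.

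Define $\phi$ on $\cO_S^\times\times F_S$ by $\phi(z,-zu)=\nu^z_1(u)$. It is fixed by $\Fx$, so $\phi=\Nm(-\phi)$. The integral maps $\cS$ onto the $p$-divisible group $\Z[1/p]$, so $-\phi$ lifts to a function of integral $0$. Hence $\phi\in V$ by \eqref{eqUnit}. We show that $\eta'=\eta-\phi$ vanishes.

By construction and (b), for every diagonal $\gamma\in\GL_2(\cO_S)$ the measure $\mu_{\gamma\eta'}$ is given by a family with $\nu_1=0$. Suppose that all these measures are given by families of a fixed level, whose non-zero members have indices in a set $\mathcal A\not\ni1$. For $v\notin S$, the relation $\eta'=Z_v^{-1}T_v\eta'$ gives
$$\mu_{\gamma\eta'}=\sum_{y\in\F_v}n(y)\,v_*\mu_{\gamma'\eta'}+(v^{-1})_*\mu_{\gamma''\eta'}$$
for some diagonal $\gamma',\gamma''\in\GL_2(\cO_S)$. Here $v_*$ is the push-forward under multiplication by $v$. The first operator kills the terms with $v\mid a$ and keeps the index of the others. The second multiplies the index by $v$. Both keep the level. So we may replace $\mathcal A$ by $\{a\in\mathcal A\mid v\nmid a\}\cup v\mathcal A$.

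Doing this for the primes which divide the elements of least degree in $\mathcal A$ increases that degree. By iteration $\mu_{\gamma\eta'}=0$ for all $\gamma$, and $\eta'=0$ by Lemma \ref{lemK}.
\end{proof}

\subsection{Kummer classes are distributions}
We now view $E_R$ inside $\cK$.

\begin{thm}\label{thmEmb}
We have $\rho(V)\subset E_R^{\Fx}$.
\end{thm}
\begin{proof}
Since $\Fx$ acts trivially on $V$, we must show that $\Pi=(\rho(V)+E_R)/E_R$ vanishes.

\emph{Step 1: $\Pi^{N_v}=0$ for all $v$.} For $m=p$ this follows from (F1) and Lemmas \ref{lemE}(3) and \ref{lemK}(1). Let $p\nmid m$.

We first check that $\GL_2(\cO_v)$ fixes $\rho(V)^{K_v}$. If $K_v$ fixes $\rho(\xi)$, then it fixes $\xi$, by Lemma \ref{lemK}(3) and (F2). Let $\xi$ have level $\fn v^i$ with $v\nmid\fn\neq1$. Then $\xi$ lies in $V(\tY(\fn))$, is rational over $L^+_{\fn v^i}$, and is unramified at $v$. The extension $L^+_{\fn v^i}/L_\fn^+$ is totally ramified above $v$. So $\xi\in V(M_\fn)$ by Lemma \ref{lemDescent}, as required. By Lemma \ref{lemE}(1), $\GL_2(\cO_v)$ also fixes $E_R^{K_v}$.

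By Lemma \ref{lemE}(2), an element of $\Pi^{G_v}$ lifts to a $K_v$-fixed vector $\eta=\rho(\xi)+x$ with $x\in E_R$. The image of $x$ in
$$E_R/E_R^{K_v}=\Big(\cS_v/\cS_v^{K_v}\otimes\bigotimes\nolimits'_{w\neq v}\cS_w\otimes R\Big)_{F_+}$$
is fixed by $\Fx$. Choose $w\neq v$. On this module, an element of $I_w$ factors through the analogous module in which $\cS_w$ is replaced by the functions vanishing at $0$. The graded pieces of the latter have the factor $C^\infty(\Xi_w)$, so it is cohomologically trivial for $\Fx$. Hence $I_wx\subset\Nm E_R+E_R^{K_v}$.

By \eqref{eqUnit} we have $\Nm I_wE_R\subset\rho(V)$, and so $I_w^2\eta\subset\rho(V)^{K_v}+E_R^{K_v}$. Thus $I_w^2$ kills $(g-1)\eta$ for all $g\in\GL_2(\cO_v)$. By Lemma \ref{lemK}(1), $\GL_2(\cO_v)$ fixes $\eta$.

Let $U_i\subset\GL_2(F_v)$ be the stabilizer of $v^i\cO_v\oplus\cO_v$, and let $\gamma=\diag(v^{-1},v)\in G_v$. Then $\eta-\gamma\eta$ lies in $E_R$ and is fixed by $U_0\cap U_2$. This group is good and has three orbits on $\Xi_v$, so its invariants in $\cS_v$ are $\cS_v^{U_0}+\cS_v^{U_1}+\cS_v^{U_2}$. By Lemma \ref{lemE}(1), $\eta-\gamma\eta=x_0+x_1+x_2$ with $x_i\in E_R^{U_i}$. The vector $\eta-x_0=\gamma\eta+x_1+x_2$ is fixed by $K_v$ and by $n(v^{-1})$. So it vanishes, and $\eta\in E_R$.

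\emph{Step 2: if $m=p$ and $\Pi\neq0$, then $\Pi^\Sigma\neq0$.} A vector is fixed by $[\cO_v^\times]$ for almost all $v$, and we treat the other primes one at a time. So consider a non-zero representation of $\GL_2(F_v)$ over $\oF_p$ without $N_v$-fixed vectors. As $1+v\cO_v$ is pro-$p$, it suffices to find a non-zero vector fixed by $[\F_v^\times]$.

Take an eigenvector $\xi$ of $[\F_v^\times]$. Then $I_v^r\xi\neq0$ for all $r$. Nakayama's lemma for the group rings of the finite groups $\F_vy$ shows that $I_v\otimes\oF_p$ is generated by eigenvectors with the faithful characters $\sigma\mapsto\sigma^{p^i}$. Taking $r$ large, we find $|v|$ generators with the same character whose product does not kill $\xi$. The partial products applied to $\xi$ realize all characters of $\F_v^\times$, including the trivial one.

\emph{Step 3.} If $\Pi\neq0$, then Propositions \ref{propES}(1) and \ref{propG}(2), with Step 2, give a non-zero vector of $\Pi$ killed by some $I_S$. This contradicts Step 1.
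\end{proof}

\section{Proof of the main theorems}\label{s4}

Let $\D=\Z_{(p)}/\Z$, and let $V_\D$ be the direct limit of the groups $V$ over all $m$ prime to $p$.

\begin{lem}\label{lemLevel}
Let $H$ be good, and let $\cU_H$ be the group of $H$-invariant units of the tower modulo constants.
\begin{enumerate}
\item If $m=p$, then $\cU_H\to V^H$ is surjective.
\item The map $\rho$ sends $\cU_H\otimes\D$ onto $E(H)^{\Fx}\otimes\D$, and there is an exact sequence
$$\cU_H\otimes\D\to V_\D^H\to H^1(\Fx,E(H)).$$
\end{enumerate}
\end{lem}
\begin{proof}
By Theorem \ref{thmEmb} and Lemma \ref{lemE}(1), $\rho(V^H)\subset(E(H)\otimes R)^{\Fx}$. The integral maps $\cS^H$ onto $\Z[1/p]$. So for $m=p$ every invariant element has the form $\Nm\phi$ with $\phi\in\cS^H$ of integral $0$. Now (1) follows from \eqref{eqUnit}.

For (2), consider the exact sequence
\begin{equation}\label{eqSign}
0\to E(H)^{\Fx}\otimes\D\to(E(H)\otimes\D)^{\Fx}\to H^1(\Fx,E(H))\to0.
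\end{equation}
The image of $\cU_H\otimes\D$ is divisible, so it lies in the first term. The functions of integral $0$ have index $q^2-1$ in $E(H)$, so by \eqref{eqUnit} the image is all of that term. Finally $\ker\rho\subset h\otimes\D=\Delta\otimes\D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
(2) Let $H$ be $\widehat\Gamma(\fn)$ or the good group $n(\hA)\widehat\Gamma(\fn)$. By Proposition \ref{propES}(2), $V(\tY(\fn)/H)$ embeds in $V^H$ for $m=p$. By Lemma \ref{lemLevel}(1) and \eqref{eqKummer}, $\Pic(\tY(\fn)/H)[p]=0$. The first choice of $H$ gives the claim for $J(\fn)$.

For the second choice, the corresponding curve covers $Y_1(\fn)$ with degree prime to $p$. For square-free $\fn$ it also covers $Y_0(\fn)$ with degree prime to $p$. So the Picard groups of these curves over $\Fs$ have no $p$-torsion. For square-free $\fn$, the cuspidal group of $X_0(\fn)$ has order prime to $p$ by \cite[Prop.~1.5]{PW}.

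(1) By (2) we may ignore $p$-primary parts, and we do so in all groups below. Put $H=\widehat\Gamma(\fn)$, $\Gamma=\SL_2(A/\fn)$ and $\cU=\cU_H=\cU(\tY(\fn))$. Let $S$ be the set of prime divisors of $\fn$.

\emph{Step 1: the group $H^1(\Fx,E(H))$.} The module $C_c^\infty(F_S^2,\Z)^H$ is free over the group ring of $F_{S,+}\cong\Z^s$, so its Koszul complex resolves $E(H)$. Evaluation at $0$ maps this complex onto $\bigwedge^\bullet\Z^s$ with zero differentials. The kernel is termwise cohomologically trivial, because $\Fx$ acts freely on the $H$-orbits in $F_S^2-\{0\}$. Taking Tate hypercohomology gives
$$H^1(\Fx,E(H))\cong\bigoplus_i\widehat H^{i+1}(\Fx,\Z)\otimes{\textstyle\bigwedge^i}\Z^s\cong(\Z/(q-1)\Z)^{2^{s-1}},$$
with trivial action of $\Gamma$.

\emph{Step 2: $J(\fn)(\Fa)_\tor/\cC(\fn)=\Pic(\tY(\fn))^\Gamma$.} By Proposition \ref{propES}(2) and Lemma \ref{lemLevel}(2), the left side embeds equivariantly in $H^1(\Fx,E(H))$. So it is fixed by $\Gamma$.

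Conversely, $\Pic(\tY(\fn))^\Gamma$ is torsion, since $\Pic(\tY(1))=0$. Lift an element of it to $\xi\in V(\tY(\fn))$. Then $(g-1)\xi$ is the class of a unit for all $g\in\Gamma$. An element $\varphi\in\Gal(\Fs/L_\fn^+)$ commutes with $\Gamma$ and fixes $\cU$. So $(\varphi-1)\xi$ is fixed by $\Gamma$, and lies in $Rh$ by \eqref{eqh}. Its order in $t_\fn$ is $0$ modulo $m$, so it vanishes. Thus $\xi$ is rational over $L_\fn^+$. This also proves the first assertion of (1).

\emph{Step 3: reduction to group cohomology.} The Picard and Brauer groups of $\tY(1)=\mathbb A^1\times\mathbb G_m$ vanish. So Hochschild--Serre and (F2) give
$$\Pic(\tY(\fn))^\Gamma=H^2(\Gamma,\cO(\tY(\fn))^\times)=\ker\big(\delta:H^2(\Gamma,\cU)\to H^3(\Gamma,\oF_q^\times)\big).$$
The group $\Gamma$ acts trivially on $\ker\rho$. So by Lemma \ref{lemLevel}(2) and (F2),
$$H^2(\Gamma,\cU)=H^1(\Gamma,\cU\otimes\D)=H^1(\Gamma,E(H)^{\Fx}\otimes\D).$$

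Evaluation at $0$ splits $E(H)$ as $\Z\oplus E'$. By Lemma \ref{lemE}(2), $H^0$ and $H^1$ of $\Gamma$ vanish on $E'\otimes\D$. They then vanish on $(E'\otimes\D)^{\Fx}$, which is the kernel of an endomorphism of $E'\otimes\D$. Now \eqref{eqSign} and Step 1 give
$$H^2(\Gamma,\cU)\cong(\Z/(q-1)\Z)^{2^{s-1}}.$$

\emph{Step 4: the image of $\delta$.} By (F2), $H^3(\Gamma,\oF_q^\times)$ is the sum over $v\in S$ of the cyclic groups $H^3(\SL_2(\F_v),\oF_q^\times)$, of orders $|v|^2-1$. We show that $\delta$ maps onto its $(q-1)$-torsion.

Let $\Gamma'=\{\diag(c,c^{-1})\mid c\in\Fx\}\subset\SL_2(\F_v)$. It acts on the unit $e=e_{A^2}((0,1/v))$ of level $v$ through a faithful character. So $e\in H^0(\Gamma',\cU(\tY(v)))$, and $\delta e$ generates $H^1(\Gamma',\oF_q^\times)$. If $\beta$ generates $H^2(\Gamma',\Z)$, then $\delta(e\cup\beta)=\delta e\cup\beta$ generates $H^3(\Gamma',\oF_q^\times)$.

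By periodicity, this class is the restriction of a generator of $H^3(\SL_2(\F_v),\oF_q^\times)$. Its corestriction is that generator times $|v|(|v|^2-1)/(q-1)$, and so has order $q-1$. Since $\delta$ commutes with corestriction and inflation, its image is $(\Z/(q-1)\Z)^s$. Hence $\ker\delta$ is free of rank $2^{s-1}-s$ over $\Z/(q-1)\Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Let $k$ be $F$ or $\oF_q(T)$. Let $H^{(0)}$ and $H^{(1)}$ be the subgroups of $\GL_2(\hA)$ with bottom row congruent to $(0,*)$ and $(0,1)$ modulo $\fn$. Both are good. Put $M^{(i)}=(M_\fn/H^{(i)})\otimes_Fk$. Then $M^{(1)}=Y_1(\fn)_k\times\mathbb G_m$ is an \'etale $(A/\fn)^\times$-covering of $M^{(0)}$, and $M^{(0)}/\mathbb G_m=Y_0(\fn)_k$.

The orbit of $(1,0)\in\Xi_v$ is stable under $\Fx$. So each $Q_J(H^{(i)})$ is a permutation module for $\Fx$, and $H^1(\Fx,E(H^{(i)}))=0$.

Let $\xi\in V(M^{(i)})$. The group $\Gal(L/F)$ is generated by $\Gal(L/k)$ and the decomposition group at $\infty$. So by Proposition \ref{propES}(2), the pull-back of $\xi$ to the tower lies in $V^{H^{(i)}}$. By Lemma \ref{lemLevel}, after enlarging $m$ if $p\nmid m$ and subtracting the class of a unit, we may assume that this pull-back is trivial.

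If $m=p$, then $\xi=0$ by separability. If $p\nmid m$, then $\xi$ is given geometrically by a character of $\{g\in H^{(i)}\mid\det g\in\Fx\}$. This character is trivial on $H^{(1)}\cap\SL_2(\hA)$, which is generated by pro-$p$ groups. So it is a power of $\det$ times a character $\chi$ of $(A/\fn)^\times$, with $\chi=1$ if $i=1$. The character $\det$ corresponds to a power of the unit $\Delta$. Galois invariance forces $\chi$ to take values in $k$.

It follows that $\Pic(M^{(1)})_\tor=0$, which is the claim for $J_1(\fn)$. It also follows that $\Pic(M^{(0)})_\tor$ consists of the line bundles $\mathcal L_\chi$ attached to the characters $\chi=\prod\chi_v$ of $\prod_{v\mid\fn}\F_v^\times$ with values in $k^\times$.

The bundle $\mathcal L_\chi$ is trivial if and only if some unit of $M^{(1)}$ transforms by $\chi$. The cusps are defined over $L_\fn$, which is linearly disjoint from $k$. So every unit is a constant times a unit over $F$, and triviality implies $\chi^{q-1}=1$. Conversely, let $f_v$ be the product of a system of representatives modulo $\Fx$ of the non-zero $v$-torsion points of the marked submodule. By Gauss's lemma $f_v$ transforms by the norm $\F_v^\times\to\Fx$. Hence $\mathcal L_\chi$ is trivial exactly when $\chi^{q-1}=1$.

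It remains to descend to $Y_0(\fn)$. If $\epsilon=1$, all stabilizers of $\mathbb G_m$ on $M^{(0)}$ equal $\Fx$. If $\epsilon=2$, there are also $2^s$ orbits with stabilizer $\F_{q^2}^\times$. They correspond to the $\F_q$-embeddings $\F_{q^2}\to A/\fn$, which give the action on the marked submodule. In either case $M^{(0)}$ has a unit of weight $q^\epsilon-1$. For $\epsilon=2$ take $\Delta$; for $\epsilon=1$ take a monomial in $\Delta$ and $f_v^{q-1}$ with $\deg v$ odd.

If the pull-back of a divisor of $Y_0(\fn)_k$ is the divisor of a form, then the stabilizers act trivially on that form. So its weight is divisible by $q^\epsilon-1$, and can be made $0$. Thus $\Pic(Y_0(\fn)_k)$ embeds in $\Pic(M^{(0)})$. For $k=F$ this gives $J_0(\fn)(F)_\tor=\cC_0(\fn)$.

Let $k=\oF_q(T)$. The bundle $\mathcal L_\chi$ descends if and only if, after a twist by some weight, all stabilizers act trivially on its fibres. For $\epsilon=1$ this is automatic. For $\epsilon=2$ it says that the restriction of $\chi$ to $\F_{q^2}^\times$ does not depend on the embedding, that is, each $\chi_v^{q-1}$ is trivial on $\F_{q^2}^\times$. So $\mathcal L_\chi\mapsto\chi^{q-1}$ identifies $\Pic(Y_0(\fn)_k)_\tor$ with the character group of $\prod_{v\mid\fn}\F_v^\times/\F_{q^\epsilon}^\times$.
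\end{proof}

\end{document}
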